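\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=80pt]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cA}{\mathsf{A}}
\newcommand{\cC}{\mathsf{C}}
\newcommand{\cD}{\mathsf{D}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\mN}{\mathbb{N}}
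\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\Rep}{\mathsf{Rep}\,}
\newcommand{\Tilt}{\mathsf{Tilt}\,}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}
\title[Prime tensor ideals and abelian envelopes]{Prime tensor ideals, abelian envelopes and quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a tensor ideal in a braided pseudo-tensor category of moderate growth, over any field, is of abelian type if and only if it is faithfully prime, and that the quotient then always has an abelian envelope. For quantum groups this attaches a braided tensor category with enough projective objects to every nilpotent orbit, which answers a question of Coulembier, Etingof and Ostrik. The criterion applies at every root of unity, and to tilting modules of reductive groups in every characteristic. We also show that, in positive characteristic, a prime tensor ideal of tilting modules need not be of abelian type.
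\end{abstract}

\maketitle

\section*{Introduction}

Many tensor categories are obtained in two steps: one takes the quotient of a category of tilting modules by a tensor ideal, and then passes to an abelian envelope. The higher Verlinde categories $\Ver_{p^n}$ of \cite{BEO} arise in this way from $SL_2$. To find out how far the procedure reaches, Coulembier, Etingof and Ostrik \cite{CEO} introduced tensor ideals \emph{of abelian type}, the kernels of linear monoidal functors to tensor categories. Such ideals are prime, and even `faithfully prime', see \ref{def:ideals}.

The main theorem of \cite{CEO} concerns $\Tilt U_\zeta(\fg)$, for a complex root of unity $\zeta$ whose order $\ell$ is odd, exceeds the Coxeter number, and is prime to $3$ in type $\mathsf{G}_2$. We call these the \emph{standard conditions}. The theorem says that all prime tensor ideals are of abelian type, and that they form a family $\cI_{\cO}$ indexed by the nilpotent orbits $\cO\subset\fg$. It was conditional on a conjecture on support varieties, which Coulembier \cite{Co3} has since proved.

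These results leave open whether the quotient by $\cI_{\cO}$ has an abelian envelope. For distinguished orbits it does, by \cite[Theorem~5.4.1]{CEO}. The proof is a Frobenius--Perron argument going back to Stroi\'nski \cite{St}, which needs the corresponding cell of tilting modules to be finite. For the other orbits the problem is posed in \cite[Question~5.4.6]{CEO}. We solve it by proving that, in a much wider setting, the necessary condition above is also sufficient.

\medskip

{\bf Main Theorem:} {\em Let $\cA$ be a braided pseudo-tensor category over any field, such that for each $X\in\cA$ there is $n$ with $\dim\End(X^{\otimes n})<n!$. A tensor ideal $\cI$ in $\cA$ is of abelian type if and only if it is faithfully prime, and in that case $\cA/\cI$ has an abelian envelope. If the field is algebraically closed, every cell of $\cA$, finite or not, is the set of indecomposable projective objects in one of these envelopes.}

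\medskip

This combines Theorems~\ref{thm:main} and~\ref{thm:cell}, where the braiding is weakened to a commutor. The growth condition holds whenever the objects are finite dimensional representations. So the theorem applies to quantum groups at all roots of unity, and to reductive groups and finite groups in all characteristics. For complex quantum groups we obtain the following, see Theorems~\ref{thm:orbits} and~\ref{thm:KL}.

\medskip

{\bf Theorem for quantum groups:} {\em
\begin{enumerate}
\item Under the standard conditions, $\Tilt U_\zeta(\fg)/\cI_{\cO}$ has an abelian envelope for every nilpotent orbit $\cO$. It has enough projective objects, and the indecomposable ones are the indecomposable tilting modules with support $\overline{\cO}$.
\item Let $\fg$ be simple. Let $\zeta$ be any root of unity if $\fg$ is of type $\mathsf{A}$, and one of sufficiently large order, with no divisibility condition, otherwise. Then every prime tensor ideal in $\Tilt U_\zeta(\fg)$ is of abelian type, these ideals are in canonical bijection with the cells, and each quotient has an abelian envelope with enough projective objects.
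\end{enumerate}}

\medskip

We do not restrict to Levi subalgebras, so the proof is independent of \cite{Co3}. In positive characteristic, we find that every prime thick tensor ideal in $\Tilt G$ comes from a tensor ideal of abelian type. In \cite[\S7.2]{CEO} this was shown for $SL_3$ with $p>3$, and a family of envelopes for general $G$ was constructed by Newton \cite{Ne}. We also answer both parts of \cite[Question~7.1.2]{CEO} on the oriented Brauer category. The negative answer to its second part shows that the word `faithfully' cannot be removed from the Main Theorem, even for $\Tilt GL_m$. Outside type $\mathsf{A}$ there remain finitely many complex roots of unity, for each $\fg$, at which we do not know whether prime ideals are faithfully prime.

For symmetric categories in characteristic zero, the fact that faithfully prime ideals are of abelian type is due to O'Sullivan \cite{OS}, see \cite[Proposition~2.2.1]{CEO}. We take from his work the idea of using presheaves modulo torsion. The new ingredient is Proposition~\ref{prop:split}, which says that every morphism splits after tensoring with a suitable non-zero morphism. Its proof was inspired by Etingof and Penneys \cite{EP}, who used a linear dependence between the $n!$ permutation braids to prove rigidity of non-negligible objects. McRae \cite{McR} has recently extended their method in another direction, to pivotal braided r-categories. The use of splitting objects to construct envelopes comes from \cite{BEO,Co0}.

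Section~\ref{sec:prel} fixes terminology. Section~\ref{sec:main} contains the proof of the Main Theorem. Section~\ref{sec:quantum} deals with quantum groups, and Section~\ref{sec:further} with the oriented Brauer category and general linear groups in positive characteristic.

\section{Preliminaries}\label{sec:prel}

Let $\bk$ be a field. We follow the terminology of \cite{CEO}, suppress associativity and unit constraints, and write $X\otimes f$ for $\id_X\otimes f$.

\subsection{Pseudo-tensor categories}

\subsubsection{} A {\bf pseudo-tensor category} over $\bk$ is an essentially small $\bk$-linear rigid monoidal category which is additive and idempotent complete, has finite dimensional morphism spaces, and has $\End(\unit)=\bk$. It is a {\bf tensor category} if it is abelian and its objects have finite length; the condition on morphism spaces is then automatic. A {\bf tensor functor} is a $\bk$-linear monoidal functor. We write $\ev_X:X^\ast\otimes X\to\unit$ and $\co_X:\unit\to X\otimes X^\ast$ for the structure maps of the left dual, and $\cR(\cA)$ for the Jacobson radical of $\cA$.

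A {\bf commutor} is an isomorphism $\sigma_{X,Y}:X\otimes Y\to Y\otimes X$, natural in both variables and subject to no other axiom. As in \cite{EP}, we say that $\cA$ has {\bf moderate growth} if for every $X\in\cA$ there is $n\ge1$ with
$$\dim_{\bk}\End(X^{\otimes n})\;<\;n!.$$
Any exponential bound on these dimensions implies this. Commutors and moderate growth pass to quotients by tensor ideals.

\subsubsection{} An {\bf abelian envelope} of $\cA$ is a faithful tensor functor $\Phi:\cA\to\cC$ to a tensor category, such that every faithful tensor functor from $\cA$ to a tensor category $\cC'$ factors through an exact tensor functor $\cC\to\cC'$, uniquely up to isomorphism. As in \cite{CEO}, we do not ask that $\Phi$ be full. We use the following criterion.

\begin{lemma}[{\cite[Corollary~4.4.4]{Co1}, \cite[Lemma~1.1.4]{CEO}}]\label{lem:GF}
A faithful tensor functor $\Phi:\cA\to\cC$ to a tensor category is an abelian envelope as soon as it has the following properties.
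\begin{enumerate}
\item[(G)] Each object of $\cC$ is a quotient of some $\Phi X$.
\item[(F)] Given $a:\Phi X\to\Phi Y$, there is $q:X'\to X$ in $\cA$ such that $\Phi(q)$ is an epimorphism and $a\circ\Phi(q)$ comes from $\cA$.
\end{enumerate}
\end{lemma}

\subsection{Tensor ideals}
Let $\cA$ be a pseudo-tensor category with commutor.

\subsubsection{}\label{def:ideals} A {\bf tensor ideal} $\cI$ is an ideal of morphisms that is stable under tensoring with objects. Because of the commutor, it is enough to check stability on one side. By adjunction, $\cI$ is determined by the spaces $\cI(U,\unit)$. A proper tensor ideal is {\bf prime} if in $\cA/\cI$ the tensor product of two non-zero morphisms is non-zero. It is {\bf faithfully prime} if in $\cA/\cI$ all maps
$$\Hom(X,Y)\otimes_{\bk}\Hom(U,V)\;\to\;\Hom(X\otimes U,Y\otimes V)$$
are injective. It is {\bf of abelian type} if it is the kernel of a tensor functor to a tensor category over $\bk$. Ideals of abelian type are faithfully prime, by \cite[Proposition~2.1.3]{CEO}.

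\subsubsection{}\label{def:thick} A {\bf thick tensor ideal} $\bI$ is a class of objects stable under isomorphisms, direct sums, summands and tensoring with arbitrary objects. It is prime if it is proper and $X\otimes Y\in\bI$ forces $X\in\bI$ or $Y\in\bI$. A tensor ideal $\cI$ gives the thick tensor ideal $\Ob(\cI)=\{X\mid \id_X\in\cI\}$. Every $\bI$ arises in this way, and there is a largest tensor ideal $\bI^{\max}$ giving $\bI$. If $\bI$ is prime and $\bk$ is algebraically closed, then $\bI^{\max}$ is faithfully prime. For these facts see \cite[2.3.1 and Proposition~2.3.3]{CEO}.

\subsubsection{}\label{def:cell} Two indecomposable objects lie in the same {\bf cell} if they generate the same thick tensor ideal. For a cell $\Gamma$ and $P\in\Gamma$, let $\cI_\Gamma$ be the sum of all tensor ideals that do not contain $\id_P$. This is independent of $P$, and $\id_P\notin\cI_\Gamma$ because $\End(P)$ is local. It follows that $\bI_\Gamma:=\Ob(\cI_\Gamma)$ is the largest thick tensor ideal disjoint from $\Gamma$, and that $\cI_\Gamma=\bI_\Gamma^{\max}$.

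\section{Tensor ideals in categories of moderate growth}\label{sec:main}

\subsection{The criterion}

\begin{theorem}\label{thm:main}
Let $\cA$ be a pseudo-tensor category over $\bk$ with commutor, and let $\cI$ be a proper tensor ideal such that $\cA/\cI$ has moderate growth.
\begin{enumerate}
\item $\cI$ is prime if and only if it is the kernel of a $\bk$-linear monoidal functor to a tensor category over some field extension of $\bk$.
\item The following are equivalent:
\begin{enumerate}
\item $\cI$ is faithfully prime;
\item $\cI$ is of abelian type;
\item $\cA/\cI$ has an abelian envelope.
\end{enumerate}
The envelope satisfies {\rm(G)} and {\rm(F)}, and it is braided, or symmetric, if $\cA$ is.
\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{sec:proof}. Until then we replace $\cA$ by $\cA/\cI$, so that $\cA$ has a commutor and moderate growth, and $\cI=0$.

\subsection{Generic splitting}

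\subsubsection{} A morphism $f$ is {\bf split} if $f=f\circ g\circ f$ for some $g$. Equivalently, it is the direct sum of an isomorphism and a zero morphism. For an arbitrary $f:X\to Y$, let $\cS_f(U,V)$ be the space of all $h:U\to V$ for which there is $g:U\otimes Y\to V\otimes X$ with
\begin{equation}\label{eq:Sf}
h\otimes f\;=\;(V\otimes f)\circ g\circ(U\otimes f).
\end{equation}
If $g$ works for $h$, then $(a\otimes X)\circ g\circ(b\otimes Y)$ works for $a\circ h\circ b$, and $Z\otimes g$ works for $Z\otimes h$. Hence $\cS_f$ is a tensor ideal. It contains $\id_P$ precisely when $P\otimes f$ is split.

\begin{prop}\label{prop:split}
For every morphism $f$ in $\cA$, the tensor ideal $\cS_f$ is non-zero.
\end{prop}

\subsubsection{}\label{def:beta} We first choose lifts of permutations. For $1\le i\le n$, let
$$\gamma_i:\;X_1\otimes\cdots\otimes X_n\;\to\;X_1\otimes\cdots\otimes X_{i-1}\otimes X_{i+1}\otimes\cdots\otimes X_n\otimes X_i$$
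be induced by $\sigma_{X_i,X_{i+1}\otimes\cdots\otimes X_n}$ if $i<n$, and let $\gamma_n$ be the identity. For $w\in S_n$ we define
$$\beta_w:\;X_1\otimes\cdots\otimes X_n\;\to\;X_{w(1)}\otimes\cdots\otimes X_{w(n)}$$
recursively, starting from $\id_\unit$ for $n=0$, by
$$\beta_w=(\beta_{w'}\otimes X_i)\circ\gamma_i.$$
Here $i=w(n)$, and $w'\in S_{n-1}$ puts the remaining factors in the required order. The map $w\mapsto(w',i)$ is a bijection from $S_n$ to $S_{n-1}\times\{1,\ldots,n\}$. All $\gamma_i$ and $\beta_w$ are isomorphisms, natural in each variable. We will not need any relation between them.

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $f:X\to Y$. By moderate growth there is $n$ for which the family
$$f^{\otimes n}\circ\beta_w:\;X^{\otimes n}\to Y^{\otimes n},\qquad w\in S_n,$$
is linearly dependent. Take $n$ minimal. Then $n\ge1$, since $\id_\unit\ne0$. Set $U=X^{\otimes(n-1)}$ and $V=Y^{\otimes(n-1)}$. Grouping the terms of a non-trivial relation according to $w(n)$ gives
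$$\sum_{i=1}^n(h_i\otimes f)\circ\gamma_i\;=\;0,$$
where each $h_i:U\to V$ is a linear combination of the morphisms $f^{\otimes(n-1)}\circ\beta_{w'}$. At least one of these combinations is non-trivial, so by minimality $h_j\ne0$ for some $j$. We have
\begin{equation}\label{eq:solve}
h_j\otimes f\;=\;-\sum_{i\ne j}(h_i\otimes f)\circ\gamma_i\circ\gamma_j^{-1}.
\end{equation}

Fix $i\ne j$. By naturality of the $\beta_{w'}$, we can write $h_i=b\circ f^{\otimes(n-1)}$ with $b\in\End(V)$. Now apply naturality of $\gamma_i\circ\gamma_j^{-1}$ to the tuple of morphisms which is $\id_X$ in the $i$-th variable and $f$ in all others. The last factor of the target of $\gamma_i\circ\gamma_j^{-1}$ is the $i$-th variable, and the last factor of its source is the $j$-th variable. Therefore
$$(f^{\otimes(n-1)}\otimes X)\circ\gamma_i\circ\gamma_j^{-1}\;=\;\theta\circ(e\otimes f),$$
where $\theta$ is another component of $\gamma_i\circ\gamma_j^{-1}$, and $e$ is a tensor product of one $\id_X$ and $n-2$ copies of $f$. It follows that
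$$(h_i\otimes f)\circ\gamma_i\circ\gamma_j^{-1}\;=\;(V\otimes f)\circ\big((b\otimes X)\circ\theta\circ(e\otimes Y)\big)\circ(U\otimes f).$$
So \eqref{eq:solve} is an equation of the form \eqref{eq:Sf}, and $0\ne h_j\in\cS_f$.
\end{proof}

\subsection{Presheaves modulo torsion}\label{sec:torsion}
In this subsection and the next we assume that the zero ideal of $\cA$ is prime. The class $\cU$ of non-zero morphisms $u:U\to\unit$ in $\cA$ is then closed under tensor products.

\subsubsection{} Let $\cP$ be the category of $\bk$-linear functors from $\cA^{\mathrm{op}}$ to all vector spaces. We regard $\cA$ as a full subcategory of $\cP$, consisting of projective objects. Day convolution extends the tensor product of $\cA$ to one on $\cP$ which preserves colimits in each variable. The commutor extends as well, and remains a braiding, or a symmetric braiding, if it was one. In particular $a\otimes b=0$ if and only if $b\otimes a=0$, for morphisms in $\cP$. Tensoring with $X\in\cA$ is exact, because $X$ has duals.

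\subsubsection{} We call $M\in\cP$ {\bf torsion} if for each $m:X\to M$ with $X\in\cA$ there is $u\in\cU$ with $u\otimes m=0$. The formulas
$$u\otimes m\;=\;m\circ(u\otimes X)\;=\;(u\otimes M)\circ(U\otimes m)$$
show that $M$ is torsion if and only if it is a sum of subobjects $M_\alpha$ with $u_\alpha\otimes M_\alpha=0$ for some $u_\alpha\in\cU$. Torsion objects are closed under subobjects, quotients and direct sums. They are closed under extensions since $\cU$ is closed under tensor products. If $M$ is torsion then so is $M\otimes N\simeq N\otimes M$ for every $N$, being a quotient of $\bigoplus_\alpha M_\alpha\otimes N$.

We denote by $\Phi:\cP\to\cD$ the Serre quotient by the torsion objects.

\begin{lemma}\label{lem:flat}
The category $\cD$ has a monoidal structure with commutor, both preserved by $\Phi$, and its tensor product is exact in each variable.
\end{lemma}
\begin{proof}
We claim that, for $M\in\cP$ and a monomorphism $\iota:N'\to N$, the kernel $z:Z\to M\otimes N'$ of $M\otimes\iota$ is torsion. Every presheaf is a filtered colimit of cokernels of morphisms in $\cA$, and filtered colimits are exact. So we can assume that we have an exact sequence
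$$X\xrightarrow{f}Y\xrightarrow{q}M\to0,\qquad X,Y\in\cA.$$
By Proposition~\ref{prop:split} there are $u\in\cU$ and $g:U\otimes Y\to X$ with $u\otimes f=f\circ g\circ(U\otimes f)$. This says that $u\otimes Y-f\circ g$ vanishes on the image of $U\otimes f$. It therefore equals $s\circ(U\otimes q)$ for some $s:U\otimes M\to Y$, and
$$q\circ s\;=\;u\otimes M.$$
Now
$$(Y\otimes\iota)\circ(s\otimes N')\circ(U\otimes z)\;=\;(s\otimes N)\circ(U\otimes M\otimes\iota)\circ(U\otimes z)\;=\;0.$$
Since $Y\otimes\iota$ is a monomorphism, $(s\otimes N')\circ(U\otimes z)=0$. Composing with $q\otimes N'$ gives $u\otimes z=0$. Hence $u\otimes Z=0$, which proves the claim.

The functors $\Phi(M\otimes-)\simeq\Phi(-\otimes M)$ are thus exact and annihilate torsion objects. So the class of morphisms with torsion kernel and cokernel is stable under tensor products. As $\cD$ is the localisation of $\cP$ at this class, the monoidal structure and the commutor descend. Exactness follows from the universal property of the Serre quotient.
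\end{proof}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $\Phi$ is faithful on $\cA$, and $\unit\in\cD$ is simple.
\item The tensor product of two non-zero objects of $\cD$ is non-zero.
\item For $X,Y\in\cA$ and $a:\Phi X\to\Phi Y$, there is $u\in\cU$ such that $a\circ\Phi(u\otimes X)$ comes from $\cA$. Moreover, $\Phi(u\otimes X)$ is an epimorphism.
\item $K:=\End_{\cD}(\unit)$ is a field and $\cD$ is a $K$-linear monoidal category. If the zero ideal of $\cA$ is faithfully prime, then $K=\bk$.
\end{enumerate}
\end{lemma}
\begin{proof}
By primeness, objects of $\cA$ have no non-zero torsion subobjects. Hence $\Phi$ is faithful on $\cA$. Every subobject of $\unit$ in $\cD$ is of the form $\Phi J$ with $J\subset\unit$ in $\cP$. If $J\ne0$, it contains some $u\in\cU$, and then it contains $u\otimes m=u\circ(U\otimes m)$ for every $m:X\to\unit$. So $\unit/J$ is torsion, which proves (1).

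Let $M,N\in\cD$ be non-zero. There is a non-zero morphism $\Phi X\to N$ with $X\in\cA$. Its adjoint $\unit\to N\otimes\Phi X^\ast$ is a monomorphism, by (1). Thus $M$ embeds into $M\otimes N\otimes\Phi X^\ast$, which proves (2).

As $Y$ has no torsion, $a$ is represented by a morphism $X'\to Y$ in $\cP$, where $X'\subset X$ and $X/X'$ is torsion. The definition of torsion, applied to $X\to X/X'$, gives $u\in\cU$ such that $u\otimes X$ factors through $X'$. The composite $U\otimes X\to X'\to Y$ is a morphism in $\cA$. By (1), $\Phi(u)$ is an epimorphism, and hence so is $\Phi(u\otimes X)$. This proves (3).

The ring $K$ is commutative, and a field by (1). For $a\in K$ we have $\sigma_{\unit,M}\circ(a\otimes M)=(M\otimes a)\circ\sigma_{\unit,M}$. Since $a\otimes M$ commutes with every endomorphism of $M$, in particular with $\sigma_{\unit,M}$, we get $a\otimes M=M\otimes a$. So the tensor product is $K$-bilinear. Finally, by (3) there are $u,v:U\to\unit$ in $\cA$ with $u\ne0$ and $\Phi(v)=a\,\Phi(u)$. Then $u\otimes v=v\otimes u$, by faithfulness. If the zero ideal is faithfully prime, this equality already holds in $\Hom(U,\unit)\otimes_{\bk}\Hom(U,\unit)$. Hence $v\in\bk u$ and $a\in\bk$.
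\end{proof}

\subsection{Finite length and rigidity}\label{sec:proof}
The argument for the next lemma is familiar from symmetric tensor categories, compare \cite[\S4]{CEO2}.

\begin{lemma}\label{lem:length}
If $X\in\cA$ and $\dim_{\bk}\End(X^{\otimes n})<n!$, then $\Phi X$ has length less than $n$.
\end{lemma}
\begin{proof}
Otherwise there is a strictly increasing chain $0=M_0\subset M_1\subset\cdots\subset M_n=\Phi X$. For $v,w\in S_n$, consider the composite
$$M_1\otimes\cdots\otimes M_n\;\to\;(\Phi X)^{\otimes n}\;\xrightarrow{\beta_w}\;(\Phi X)^{\otimes n}\;\to\;\bigotimes_{i=1}^n\Phi X/M_{v(i)-1}.$$
By naturality, it is an isomorphism followed by the tensor product of the morphisms $M_{w(i)}\to\Phi X/M_{v(i)-1}$. If $w\ne v$, then $w(i)<v(i)$ for some $i$, so the composite is zero. If $w=v$, its image is $\bigotimes_iM_{v(i)}/M_{v(i)-1}$, which is non-zero by Lemma~\ref{lem:basic}(2). So the $n!$ endomorphisms $\beta_w$ of $X^{\otimes n}$ are linearly independent, a contradiction.
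\end{proof}

\begin{prop}\label{prop:C}
The full subcategory $\cC\subset\cD$ of quotients of the objects $\Phi Y$, with $Y\in\cA$, is a tensor category over $K$.
\end{prop}
\begin{proof}
Consider a subobject $\Phi N\subset\Phi Y$, with $N\subset Y$ in $\cP$. The presheaf $N$ is the directed union of the images of the morphisms $X\to N$ with $X\in\cA$. By Lemma~\ref{lem:length}, we can choose such an image $N_0$ for which $\Phi N_0$ has maximal length. Then $N/N_0$ is a union of torsion objects, so $\Phi N=\Phi N_0$. Hence every subobject of $\Phi Y$ is the image of some $\Phi(f)$. It follows that $\cC$ is closed under subquotients, and that its objects are the cokernels of the morphisms $\Phi(f)$. It is also closed under finite direct sums and tensor products, and its objects have finite length.

It remains to construct duals. We omit $\Phi$ from the notation. Let $q:Y\to M$ be the cokernel of $f:X\to Y$, and let $i:M'\to Y^\ast$ be the kernel of $f^\ast$. By Lemma~\ref{lem:flat}, there are unique morphisms $\varepsilon:M'\otimes M\to\unit$ and $\eta:\unit\to M\otimes M'$ with
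$$\varepsilon\circ(M'\otimes q)=\ev_Y\circ(i\otimes Y)\quad\mbox{and}\quad(M\otimes i)\circ\eta=(q\otimes Y^\ast)\circ\co_Y.$$
The duality relations for $Y$ give
$$(M\otimes\varepsilon)\circ(\eta\otimes M)\circ q=q\quad\mbox{and}\quad i\circ(\varepsilon\otimes M')\circ(M'\otimes\eta)=i.$$
Cancelling $q$ and $i$ shows that $M'\in\cC$ is a left dual of $M$. Right duals are obtained in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the zero ideal is prime, then $\Phi:\cA\to\cC$ is a faithful $\bk$-linear monoidal functor to a tensor category over $K$. Conversely, tensor products of non-zero morphisms in a tensor category are non-zero. This proves (1).

In (2), clearly (c) implies (b), and (b) implies (a) by \ref{def:ideals}. Assume (a). Then $K=\bk$ by Lemma~\ref{lem:basic}(4). Property (G) holds by definition of $\cC$, and (F) is Lemma~\ref{lem:basic}(3). So $\Phi:\cA\to\cC$ is an abelian envelope by Lemma~\ref{lem:GF}. A braiding or symmetric braiding passes from $\cA$ to $\cP$, and from there to $\cD$ and $\cC$.
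\end{proof}

\begin{remark}\label{rem:growth}
\begin{enumerate}
\item Suppose that $\dim\End(X^{\otimes n})\le c^n$ for some $c\in\mZ_{>0}$ and all $n$. Apply Lemma~\ref{lem:length} to $X^{\otimes m}$ with $n=3c^m$. Since $n!>(n/3)^n$, the length of $(\Phi X)^{\otimes m}$ is less than $3c^m$. So exponential bounds in $\cA$ make $\cC$ a tensor category of moderate growth in the usual sense.
\item The growth condition cannot be omitted. In Deligne's category from \cite[Example~2.2.3]{CEO}, the zero ideal is faithfully prime but not of abelian type.
\end{enumerate}
\end{remark}

\subsection{Cells and projective objects}
For categories of moderate growth, the first part of the next theorem removes the finiteness assumption from \cite[Theorem~2.4.1]{CEO}. The last part refines \cite[Theorem~2.3.2]{CEO}.

\begin{theorem}\label{thm:cell}
Let $\bk$ be algebraically closed, and let $\cA$ be a pseudo-tensor category of moderate growth with commutor.
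\begin{enumerate}
\item For every cell $\Gamma$, the ideal $\cI_\Gamma$ is of abelian type and $\cA/\cI_\Gamma$ has an abelian envelope $\Phi:\cA/\cI_\Gamma\to\cC_\Gamma$. For $P\in\Gamma$ and every morphism $f$, the morphism $P\otimes f$ is split in $\cA/\cI_\Gamma$.
\item The category $\cC_\Gamma$ has enough projective objects, and $\Phi$ gives a bijection between the isomorphism classes in $\Gamma$ and those of indecomposable projective objects. For $P\in\Gamma$ and $X\in\cA$, it gives an isomorphism
$$\Hom_{\cA/\cI_\Gamma}(P,X)\;\xrightarrow{\sim}\;\Hom_{\cC_\Gamma}(\Phi P,\Phi X).$$
\item If $\cR(\cA)$ is nilpotent, then $\Gamma\mapsto\cI_\Gamma$ is a bijection from cells to prime tensor ideals.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1) and (2) we work in $\cA/\cI_\Gamma$. There the objects of $\Gamma$ are non-zero. Their endomorphism algebras in $\cA$ are local, so they remain indecomposable, and non-isomorphic ones remain non-isomorphic. Let $P\in\Gamma$. By definition of $\cI_\Gamma$,
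\begin{equation}\label{eq:min}
\mbox{every non-zero tensor ideal in $\cA/\cI_\Gamma$ contains $\id_P$.}
\end{equation}
With Proposition~\ref{prop:split}, this shows that $P\otimes f$ is split for every $f$.

Suppose that $f\otimes g=0$ with $f,g\ne0$. Applying \eqref{eq:min} to $\{h\mid h\otimes g=0\}$, and then to $\{h\mid P\otimes h=0\}$, gives $P\otimes P=0$. This is impossible, as $P$ is a summand of $P\otimes P^\ast\otimes P\simeq P\otimes P\otimes P^\ast$. So $\cI_\Gamma$ is prime, and we have the categories $\cP$, $\cD$ and $\cC$ attached to $\cA/\cI_\Gamma$.

Let $m:P\to M$ be a morphism to a torsion presheaf. The tensor ideal $\{h\mid m\otimes h=0\}$ is non-zero, so it contains $\id_P$ and hence $\ev_P$. Therefore
$$m\;=\;(m\otimes\ev_P)\circ(\co_P\otimes P)\;=\;0.$$
Thus $P$ is a projective object of $\cP$ with no non-zero morphisms to torsion objects. By the definition of morphisms in a Serre quotient, $\Hom_{\cP}(P,M)\to\Hom_{\cD}(\Phi P,\Phi M)$ is then bijective for all $M\in\cP$, and $\Phi P$ is projective. In particular the non-zero $K$-algebra $\End(\Phi P)$ is finite dimensional over $\bk$, so that $K=\bk$. Hence $\cC_\Gamma:=\cC$ is the abelian envelope, as in the proof of Theorem~\ref{thm:main}.

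Every object of $\cC$ is a quotient of some $\Phi X$, and hence of $\Phi(X\otimes P^\ast\otimes P)$. An indecomposable summand of $X\otimes P^\ast\otimes P$ in $\cA$ either lies in $\Gamma$, or generates a thick tensor ideal disjoint from $\Gamma$ and vanishes in $\cA/\cI_\Gamma$. So every object of $\cC$ is a quotient of a direct sum of objects in $\Phi(\Gamma)$. This completes the proof of (1) and (2).

For (3), let $\cI$ be prime and set $\cR=\cR(\cA)$. Take $j\ge0$ maximal such that there is $u\in\cR^j(U,\unit)$ outside $\cI$. We can assume that $U$ is indecomposable. A tensor ideal $\cJ\supsetneq\cI$ contains some $v:V\to\unit$ outside $\cI$. Then $u\circ(U\otimes v)=u\otimes v\notin\cI$, so $U\otimes v\notin\cR$ by maximality of $j$. Hence $U\otimes v$ is a split epimorphism onto $U$, and $\id_U\in\cJ$. Since $\id_U\notin\cI$, we conclude that $\cI=\cI_\Gamma$ for the cell $\Gamma$ of $U$. Finally, if $\cI_\Gamma=\cI_{\Gamma'}$, then by \ref{def:cell} the thick tensor ideal generated by either cell contains the other. So $\Gamma=\Gamma'$.
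\end{proof}

\section{Quantum groups}\label{sec:quantum}

\subsection{Arbitrary parameters}
Let $\bk$ be algebraically closed. Let $U_\zeta(\fg)$ be Lusztig's quantum group over $\bk$, attached to a semisimple Lie algebra $\fg$ and a root of unity $\zeta\in\bk$. Its type~1 tilting modules are closed under tensor products, see \cite{Ka}, and form a braided pseudo-tensor category $\Tilt U_\zeta(\fg)$. Similarly, a connected reductive group $G$ over $\bk$ gives a symmetric pseudo-tensor category $\Tilt G$.

\begin{theorem}\label{thm:all}
Let $\cA$ be $\Tilt U_\zeta(\fg)$ or $\Tilt G$, with no restriction on $\zeta$ or on the characteristic.
\begin{enumerate}
\item The tensor ideals of abelian type in $\cA$ are the faithfully prime ones, and all corresponding quotients have abelian envelopes.
\item Every prime thick tensor ideal is $\Ob(\cI)$ for some $\cI$ of abelian type.
\item Every cell $\Gamma$ is the set of indecomposable projective objects in the envelope of $\cA/\cI_\Gamma$.
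\end{enumerate}
\end{theorem}
\begin{proof}
We have $\dim\End(T^{\otimes n})\le(\dim_{\bk}T)^{2n}$, so Theorems~\ref{thm:main} and~\ref{thm:cell} apply. For (2), take $\cI=\bI^{\max}$ as in \ref{def:thick}.
\end{proof}

By Remark~\ref{rem:growth}(1), the envelopes obtained from $\Tilt G$ are symmetric tensor categories of moderate growth. In positive characteristic they are therefore test cases for \cite[Conjecture~1.4]{BEO}.

\subsection{A tensor category for every nilpotent orbit}

\subsubsection{}\label{sec:facts} Let $\bk=\mC$ and impose the standard conditions on $\zeta$. A tilting module $T$ has a support variety $\supp(T)$, which is a closed union of nilpotent orbits in $\fg$. We use the following two facts.
\begin{enumerate}
\item[(a)] The cells of $\Tilt U_\zeta(\fg)$ are the classes $\Gamma_{\cO}$ of indecomposable modules with support $\overline{\cO}$, one for each nilpotent orbit $\cO$. The largest thick tensor ideal disjoint from $\Gamma_{\cO}$ is $\bI_{\cO}=\{T\mid\cO\not\subset\supp(T)\}$. This is the classification from \cite{Os}, in the form given in \cite[Proposition~5.1.1]{CEO}.
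\item[(b)] The radical of $\Tilt U_\zeta(\fg)$ is nilpotent, by \cite[Lemma~5.2.2]{CEO}.
\end{enumerate}
By (a), the ideal $\cI_{\cO}:=\bI_{\cO}^{\max}$ of \cite{CEO} is our $\cI_{\Gamma_{\cO}}$.

\begin{theorem}\label{thm:orbits}
Let $\cO$ be any nilpotent orbit.
\begin{enumerate}
\item If $\supp(T)\subset\overline{\cO}$, then $T\otimes f$ is split for every morphism $f$ in $\Tilt U_\zeta(\fg)/\cI_{\cO}$.
\item The category $\Tilt U_\zeta(\fg)/\cI_{\cO}$ has an abelian envelope $\cC(\fg,\ell,\cO)$. This is a braided tensor category with enough projective objects, and these form a category equivalent to the full subcategory of $\Tilt U_\zeta(\fg)/\cI_{\cO}$ on the modules in {\rm(1)}.
\end{enumerate}
Moreover, the $\cI_{\cO}$ are all the prime tensor ideals.
\end{theorem}
\begin{proof}
If $\supp(T)\subset\overline{\cO}$, then each indecomposable summand of $T$ lies in $\Gamma_{\cO}$ or in $\bI_{\cO}$. So everything follows from Theorem~\ref{thm:cell} and \ref{sec:facts}.
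\end{proof}

Part (1) is the affirmative answer to \cite[Question~5.4.6]{CEO}.

\subsection{Other roots of unity}
We keep $\bk=\mC$, let $\fg$ be simple, and drop the standard conditions.

\subsubsection{} We say that $(\fg,\zeta)$ satisfies {\bf(KL)} if, possibly after replacing $\zeta$ by a Galois conjugate, the Kazhdan--Lusztig equivalence holds. By this we mean that $\Rep U_\zeta(\fg)$ is equivalent, as a highest weight category, to the category of $\fg$-integrable modules of finite length in category $\mathcal{O}$ for $\hat{\fg}$, at a negative rational shifted level. This is known for all $\zeta$ in type $\mathsf{A}$, and for $\zeta$ of sufficiently large order in every type, see \cite{KL}, \cite[\S8.4]{Lu} and the survey \cite{Ta}.

\begin{theorem}\label{thm:KL}
If $(\fg,\zeta)$ satisfies {\rm(KL)}, then $\Gamma\mapsto\cI_\Gamma$ is a bijection from the cells of $\Tilt U_\zeta(\fg)$ to its prime tensor ideals. All of these are of abelian type, and each quotient has an abelian envelope with enough projective objects.
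\end{theorem}

By Theorem~\ref{thm:cell}, we only have to extend \ref{sec:facts}(b). The proof in \cite{CEO} translates to a regular block, which need not exist here. We pass to the Koszul dual side instead.

\subsubsection{} Let $W$ be an irreducible affine Coxeter group, and let $J,J'$ be proper subsets of its set of simple reflections. Consider a negative level block of affine category $\mathcal{O}$ with integral Weyl group $W$, whose antidominant weight has stabiliser $W_{J'}$. By \cite{Fi}, this block, with its labelling of simple and Verma modules, depends only on $(W,J')$. So we can take it to be an integral block for an untwisted affine Lie algebra. Let $\sO(J,J')$ be the category of finite length objects in its parabolic subcategory of type $J$. It is the directed union of its truncations. These are highest weight categories with finitely many simple objects, and extensions can be computed in any truncation containing both objects.

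Ringel duality, followed by the parabolic-singular Koszul duality of \cite{SVV}, has the following consequence. The endomorphism algebra of the sum of the indecomposable tilting objects in a truncation of $\sO(J,J')$ is, up to taking opposites, the Yoneda algebra of the sum of the simple objects in the corresponding truncation of $\sO(J',J)$. This algebra is Koszul, so it is generated in degrees $0$ and $1$. Hence, for $M\ge1$,
\begin{equation}\label{eq:koszul}
\cR\big(\Tilt\sO(J,J')\big)^M=0\quad\Longleftrightarrow\quad\Ext^i_{\sO(J',J)}=0\;\mbox{ for all }i\ge M.
\end{equation}

\begin{lemma}\label{lem:gldim}
If $\Ext^i$ vanishes on $\sO(\varnothing,J)$ for $i>d$, then it vanishes on $\sO(J',J)$ for $i>2d$.
\end{lemma}
\begin{proof}
Let $\sO$ be a truncation of $\sO(\varnothing,J)$ and $\sO'\subset\sO$ its parabolic subcategory of type $J'$. We write $\Delta,\nabla$ and $\Delta',\nabla'$ for their standard and costandard objects. The functor $Z$ which takes the largest quotient in $\sO'$ is left adjoint to the inclusion, so it preserves projective objects.

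Let $\lambda,\mu$ be highest weights of simple objects in $\sO'$. The BGG resolution for the Levi subalgebra gives a coresolution of $\nabla'(\mu)$ by the modules $\nabla(w\cdot\mu)$, $w\in W_{J'}$, each placed in the degree given by the length of $w$. For $w\ne1$ the weight $w\cdot\mu$ is not $J'$-dominant, so it differs from $\lambda$. Thus $\Ext^i_{\sO}(\Delta(\lambda),\nabla'(\mu))=0$ for $i>0$. The same then holds with $\nabla'(\mu)$ replaced by any injective object $I$ of $\sO'$.

Let $P_\bullet$ be a projective resolution of $\Delta(\lambda)$ in $\sO$ of length at most $d$. The complex $\Hom(ZP_\bullet,I)=\Hom(P_\bullet,I)$ is exact in positive degrees for all such $I$. So $ZP_\bullet$ is a projective resolution of $Z\Delta(\lambda)=\Delta'(\lambda)$. Standard objects in $\sO'$ thus have projective dimension at most $d$, and by duality costandard objects have injective dimension at most $d$. By the first bound, the $d$-th cosyzygy of any object of $\sO'$ has a costandard filtration. By the second, that object has injective dimension at most $2d$.
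\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KL}]
Nilpotence of the radical is not affected by Galois conjugation. By (KL), each block of $\Rep U_\zeta(\fg)$ is of the form $\sO(J,J')$. Here $W$ is the affine Weyl group of $\fg$ or of its Langlands dual, $J$ generates the finite Weyl group, and only $J'$ depends on the block.

Again by the Kazhdan--Lusztig equivalence, $\sO(J,\varnothing)$ is the principal block of a quantum group for $\fg$ or its Langlands dual, at a root of unity of large prime order. By \ref{sec:facts}(b), we have $\cR(\Tilt\sO(J,\varnothing))^{d+1}=0$ for some $d$. Applying \eqref{eq:koszul}, Lemma~\ref{lem:gldim} and \eqref{eq:koszul} once more gives $\cR(\Tilt\sO(J,J'))^{2d+1}=0$ for all $J'$. So the radical of $\Tilt U_\zeta(\fg)$ is nilpotent, and Theorem~\ref{thm:cell} applies.
\end{proof}

\begin{remark}
Outside the standard conditions we do not claim a labelling of the cells by nilpotent orbits. Condition (KL) is needed only to show that the $\cI_\Gamma$ exhaust the prime ideals. Their envelopes exist without it, by Theorem~\ref{thm:all}.
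\end{remark}

\section{Further cases in positive characteristic}\label{sec:further}

Let $\bk$ be algebraically closed of characteristic $p>0$.

\subsection{The oriented Brauer category}
For $\delta\in\mF_p$, let $(\Rep GL)_\delta$ be the symmetric pseudo-tensor category freely generated by an object $V$ of dimension $\delta$, so that $\End(V^{\otimes n})=\bk S_n$. Its zero ideal is of abelian type by Deligne's ultraproduct construction, see \cite{EHO}. The following theorem therefore answers \cite[Question~7.1.2(1)]{CEO}.

\begin{theorem}\label{thm:OB}
Every non-zero faithfully prime tensor ideal $\cI$ in $(\Rep GL)_\delta$ is of abelian type, and the quotient has an abelian envelope.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}, it suffices to show that the quotient has moderate growth. We use Latyshev's counting argument \cite{La} from the theory of polynomial identities. By adjunction, $\cI$ contains a non-zero $a\in\bk S_d$ for some $d\ge2$. After multiplying by a permutation, we can assume that the order-reversing permutation occurs in $a$.

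Suppose that $w\in S_n$ has a decreasing subsequence of length $d$. Let $a$ act on the corresponding $d$ positions, and compose with the permutation obtained from $w$ by sorting this subsequence increasingly. The result lies in $\cI$, and it expresses $w$ modulo $\cI$ through lexicographically smaller permutations. So in the quotient $\End(V^{\otimes n})$ is spanned by the permutations with no such subsequence. Each of these is a union of $d-1$ increasing subsequences, so there are at most $(d-1)^{2n}$ of them.

Any object $X$ is a summand of a direct sum of, say, $r$ words of length at most $s$ in $V$ and $V^\ast$. By adjunction, $\dim\End(X^{\otimes n})\le r^{2n}(d-1)^{2sn}$ in the quotient.
\end{proof}

\subsubsection{} For $X\in\Ver_{p^r}$ of dimension $\delta$, let $\cJ_X$ be the kernel of the symmetric tensor functor $(\Rep GL)_\delta\to\Ver_{p^r}$ with $V\mapsto X$. These ideals are studied in \cite[\S5]{Co2}. From here on we use the recent result \cite[Proposition~4.2]{CFNO} that $\Ver_{p^r}$ is subterminal: any two exact symmetric tensor functors from a symmetric tensor category to $\Ver_{p^r}$ are isomorphic.

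\begin{prop}\label{prop:inj}
If $\cJ_X=\cJ_Y$, then $X\simeq Y$.
\end{prop}
\begin{proof}
The quotient by $\cJ_X$ maps faithfully to a finite tensor category, so it has moderate growth. By Theorem~\ref{thm:main} it has a symmetric abelian envelope $\cC$. The functors defined by $X$ and $Y$ extend to exact tensor functors $\cC\to\Ver_{p^r}$, and these are symmetric by (G). They are therefore isomorphic, and they send $\Phi V$ to $X$ and to $Y$.
\end{proof}

\subsection{Prime ideals that are not of abelian type}
The first part of the next theorem answers \cite[Question~7.1.2(2)]{CEO}. The second shows that the equality of prime ideals and ideals of abelian type does not extend to tilting modules in all characteristics.

\begin{theorem}\label{thm:counter}
The following categories have a prime tensor ideal which is not faithfully prime, and hence not of abelian type:
\begin{enumerate}
\item $(\Rep GL)_\delta$, for every $\delta\in\mF_p$;
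\item $\Tilt GL_m$, for every $m\ge4p^2$.
\end{enumerate}
\end{theorem}

We need two lemmas. The proof of the first follows an argument of O'Sullivan, see \cite[Lemma~1.2.2]{CEO}.

\begin{lemma}\label{lem:descent}
Let $F$ be a $\bk$-linear monoidal functor from a pseudo-tensor category $\cA$ to a tensor category over an extension $K$ of $\bk$. If its kernel $\cI$ is faithfully prime, then the $K$-linear extension of $F$ to $\cA\otimes_{\bk}K$ has kernel $\cI\otimes_{\bk}K$.
\end{lemma}
\begin{proof}
If not, take a relation $\sum_{i=1}^na_iF(f_i)=0$ with $a_i\in K^\times$ and parallel morphisms $f_i$ that are $\bk$-linearly independent modulo $\cI$. Choose it with $n\ge1$ minimal, over all sources and targets. Clearly $n>1$. The morphisms $g_i=f_i\otimes f_1-f_1\otimes f_i$, for $i>1$, are linearly independent modulo $\cI$ by faithful primeness. They satisfy $\sum_{i>1}a_iF(g_i)=0$, a contradiction.
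\end{proof}

\subsubsection{} We now work over an algebraically closed extension $K$ of $\bk$. By \cite{BEO}, the defining functor $F:\Tilt SL_2\to\Ver_{p^3}$ is fully faithful on the modules $T(i)$ with $i\le p^3-2$, and $FT(i)$ is projective for $p^2-1\le i\le p^3-2$. Composing
$$\Rep SL_2\;\to\;D^b(\Rep SL_2)\;\simeq\;K^b(\Tilt SL_2)\;\xrightarrow{F}\;D^b(\Ver_{p^3})$$
with total cohomology gives, by the K\"unneth formula, a symmetric tensor functor $H=\bigoplus_iH^i$. Its target is the tensor category of $\mZ$-graded objects in $\Ver_{p^3}$, with the Koszul sign rule.

\begin{lemma}\label{lem:family}
There are $SL_2$-modules $M_t$, for $t\in K$, of dimension at most $4p^2$, such that the objects $H(M_t)$ lie in degree zero and are pairwise non-isomorphic.
\end{lemma}
\begin{proof}
Put $St=T(p-1)$, and denote the Frobenius twist by $(1)$. By Donkin's tensor product formula \cite{Do}, $St\otimes T^{(1)}$ is tilting whenever $T$ is. Let $L$ be the simple module with highest weight $a+pb+p^2c$, where $0\le a,b,c<p$. By Steinberg's formula,
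$$T(p^2-1)\otimes L\;\simeq\;T(a)\otimes St\otimes\big(T(b)\otimes St\otimes T(c)^{(1)}\big)^{(1)},$$
which is tilting. Since $FT(p^2-1)\ne0$, it follows that $H^i(L)=0$ for $i\ne0$. By the long exact sequence, $H$ is exact and concentrated in degree zero on modules with weights below $p^3$.

Consider $P=T(2p^2-2)\simeq T(2p-2)\otimes T(2p-2)^{(1)}$, of dimension $4p^2$. Its Weyl factors have the four distinct highest weights $2p^2-2$, $2p^2-2p$, $2p-2$ and $0$. So $\End(P)$ has dimension four, and it equals $K[x,y]/(x^2,y^2)$, where $x$ and $y$ come from the two tensor factors. Let $M_t$ be the cokernel of $x+ty$. As $p^2-1\le2p^2-2\le p^3-2$, the object $FP$ is projective with the same endomorphism algebra, and $H(M_t)$ is the cokernel of $F(x+ty)$. The $\End(FP)$-module $\Hom(FP,H(M_t))$ therefore has annihilator $(x+ty)$, which determines $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
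Let $m\ge4p^2$, with image $\delta$ in $\mF_p$. Every $\delta$ arises in this way. The category $(\Rep GL)_\delta$ over $\bk$ has at most $2^{|\bk|}$ tensor ideals, and we choose $K$ of larger cardinality.

Let $N_t$ be the $m$-dimensional direct sum of $M_t$ and a trivial module. Extension of scalars, restriction along $SL_2\to GL(N_t)$ and $H$ define a $\bk$-linear symmetric monoidal functor on $\Tilt GL_m$. Its kernel $\cI'_t$ is prime. The preimage $\cI_t$ of $\cI'_t$ under $(\Rep GL)_\delta\to\Tilt GL_m$ is also prime, and it is the kernel of the $\bk$-linear symmetric monoidal functor with $V\mapsto H(N_t)$.

By the choice of $K$, there are $s\ne t$ with $\cI_s=\cI_t$ and $\dim M_s=\dim M_t$. Suppose that $\cI_t$ is faithfully prime. Then $\cJ_{H(N_s)}=\cJ_{H(N_t)}$ over $K$, by Lemma~\ref{lem:descent}. Proposition~\ref{prop:inj}, applied over $K$, gives $H(N_s)\simeq H(N_t)$. Cancelling the trivial summands contradicts Lemma~\ref{lem:family}. So $\cI_t$ is not faithfully prime. Neither is $\cI'_t$, since preimages of faithfully prime ideals under tensor functors are faithfully prime.
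\end{proof}

\begin{remark}
These examples have $p$ below the Coxeter number. For larger $p$, \cite[Question~7.2.1]{CEO} asks in particular whether prime tensor ideals in $\Tilt G$ are faithfully prime. We do not settle this. By Theorem~\ref{thm:all}, it is equivalent to asking whether they are all of abelian type.
\end{remark}

\end{document}
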